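\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\Va}{{\mathcal V}}
\newcommand{\dm}{{\mathfrak d}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wto}{\rightharpoonup}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Concentration sets of arbitrary dimension]{On the structure of concentration sets of arbitrary dimension for singularly perturbed elliptic equations}
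\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find necessary conditions for the concentration of positive solutions of singularly perturbed $p$-Laplace Schr\"odinger equations on sets of any dimension. Nothing is assumed on symmetry, on the profile of the solutions, or on the regularity of the limit set. For power nonlinearities, every limit of the energy is carried by a sum of varifolds of dimensions $0,\dots,n$, which is stationary for the sum of the weighted volumes of Ambrosetti, Malchiodi and Ni. If the energy is of order $\eps^{n-k}$, no dimension above $k$ occurs and the $k$-dimensional part is rectifiable. Its density is quantized wherever the lower dimensional parts are absent. These parts cannot be omitted: we construct solutions concentrating on a circle which is not a weighted geodesic and contains no critical point of the potential.
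\end{abstract}
\maketitle

\section{Introduction}

\noindent
Let $\Omega\subset\R^n$ be open, $n\geq2$, and let $1<p<\infty$. We study the behaviour as $\eps\to0$ of weak solutions of
\begin{equation}
\label{problem}
\tag{$P_\eps$}
\begin{cases}
-\eps^p\dvg(\alpha(x)|\nabla u|^{p-2}\nabla u)+V(x)u^{p-1}=K(x)f(u) & \text{in $\Omega$}\\
u>0 & \text{in $\Omega$}.
\end{cases}
\end{equation}
The coefficients $\alpha,V,K\in C^1(\Omega)$ are positive. The nonlinearity $f\colon[0,\infty)\to\R$ is continuous and, with $F(s)=\int_0^sf(t)\,dt$, satisfies
\begin{equation}
\label{hypf}
\lim_{s\to0^+}\frac{f(s)}{s^{p-1}}=0,\qquad 0<\vartheta F(s)\leq f(s)s\quad\text{for $s>0$},
\end{equation}
for some $\vartheta>p$. Our results are local, so no boundary condition is imposed. The model case is $f(s)=s^{q-1}$ with $q>p$, for which we set
\begin{equation}
\label{sigma}
\Sigma_t:=\alpha^{\frac{n-t}{p}}\,V^{\theta_t}\,K^{-\frac{p}{q-p}},\qquad
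\theta_t:=\frac{q}{q-p}-\frac{n-t}{p},\qquad t\in[0,n].
\end{equation}
Up to a constant factor, $\Sigma_k(z)$ is the energy of a ground state in $\R^{n-k}$ with coefficients frozen at $z$. In particular, $\Sigma_0$ is the usual ground-state function.

The location of a single spike is well understood. It must be a critical point of $\Sigma_0$, as shown for $p=2$ by Wang~\cite{wang}, Wang and Zeng~\cite{wz}, and Ambrosetti, Badiale and Cingolani~\cite{abc}. Secchi and Squassina~\cite{ss} obtained the corresponding conditions for quasi-linear operators and general $f$, by means of the Pucci--Serrin identity.

Solutions may also concentrate on sets of positive dimension. For $p=2$ and $\alpha=K=1$, Ambrosetti, Malchiodi and Ni~\cite{amn} derived formally the condition
\begin{equation}
\label{amn}
\mathbf H=\nabla^\perp\log\Sigma_k
\end{equation}
for concentration on a $k$-dimensional submanifold with mean curvature vector $\mathbf H$. It expresses stationarity for the weighted volume $\int\Sigma_k\,d\Ha^k$. Their conjecture that nondegenerate solutions of~\eqref{amn} are concentration sets was proved in~\cite{dkw,wwy,msy}. Much less is known about necessity. It was established in~\cite{amn} for radial solutions, and recently by Duan, Wei and Yang~\cite{dwy} for smooth closed curves in the plane, when the solution is assumed to be a small perturbation of the one-dimensional ground state. We know of no result in which the dimension, the rectifiability and the profile are conclusions rather than hypotheses.

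Our aim is to prove such a result. We take any locally bounded sequence of solutions of~\eqref{problem} and any limit $\mu$ of their normalized energy densities (see Definition~\ref{admissible}). In the model case we show that
\[
\mu=\sum_{j=0}^n\Sigma_j\,\|\Va_j\|,
\]
where $\Va_j$ is a $j$-dimensional varifold, and that
\begin{equation}
\label{mixed}
\sum_{j=0}^n\int\big(\Sigma_j\dvg_T\xi+\nabla\Sigma_j\cdot\xi\big)\,d\Va_j(x,T)=0
\quad\text{for all $\xi\in C^1_c(\Omega,\R^n)$}
\end{equation}
(see Theorem~\ref{power}). Thus the limit is stationary for the \emph{sum} of the weighted volumes of all dimensions. The size of the energy decides which dimensions occur. If it is $o(\eps^{n-k})$, then $\Va_j=0$ for all $j\geq k$. If it is of order $\eps^{n-k}$, then $\Va_k$ is rectifiable, and a sharp inequality holds between mass and energy. When $p=2$ and this inequality is an equality, the limit is a fixed multiple of an \emph{integral} varifold which solves~\eqref{amn} (see Theorem~\ref{integral}). All this follows from Theorem~\ref{mainth}, which is valid for every $f$ satisfying~\eqref{hypf}.

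The mixture of dimensions in~\eqref{mixed} does occur, and \eqref{amn} is not a necessary condition. In Theorem~\ref{example} we construct solutions which concentrate on a circle, for a potential that has neither critical points nor closed weighted geodesics. The condition which replaces~\eqref{amn} for smooth concentration sets is given in Corollary~\ref{smooth}.

These results are a counterpart for~\eqref{problem} of the theory of Hutchinson and Tonegawa~\cite{ht} for the Allen--Cahn equation. That theory rests on Modica's inequality~\cite{modica} and on the resulting monotonicity formula. Here the energy density changes sign, and there is no $k$-dimensional monotonicity formula, since spikes, curves and sheets all occur for the same equation. The trace and density bounds needed in the rectifiability theorem of Ambrosio and Soner~\cite{as} are therefore unavailable.

As in~\cite{ss}, we start from the Pucci--Serrin identity. The main new point is that the stress tensor of a \emph{positive} solution is nonnegative after averaging on any scale much larger than $\eps$ (Proposition~\ref{tension}). To prove it, we observe that the minimum of $u$ over a segment is a supersolution when the half-length of the segment is regarded as a space variable. This uses reflections, and for this reason we do not cover the anisotropic operators of~\cite{ss}. We then test the stress tensor with solutions of a Monge--Amp\`ere equation, an idea due to Serre~\cite{serre}. This takes the place of the monotonicity formula.

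\section{The Quasi-linear Case}

In this section $p>1$ is arbitrary. We write $A:B$ for the scalar product of matrices, $\Pi_T$ for the orthogonal projection onto a subspace $T$, and $\wto$ for local weak$^*$ convergence of measures. The letters $C,c$ denote positive constants which may depend on a fixed compact subset of $\Omega$, but not on the index $h$.

\subsection{Limit measures and their first properties}

\begin{definition}
\label{admissible}
Let $\eps_h\to0$ and $M_h>0$. A sequence $u_h\in W^{1,p}_{\rm loc}(\Omega)$ of solutions of $(P_{\eps_h})$ is \emph{admissible with normalization} $(M_h)$ if, for every compact $Z\subset\Omega$,
\begin{equation}
\label{bounds}
\sup_h\|u_h\|_{L^\infty(Z)}<\infty\quad\text{and}\quad\sup_h\frac1{M_h}\int_Zu_h^p\,dx<\infty.
\end{equation}
\end{definition}

\begin{remark}
For solutions of finite energy in $\R^n$, the second bound holds by~\eqref{hypf} whenever $M_h$ is at least a fixed multiple of the energy of $u_h$. For subcritical powers the first bound is automatic for large $h$, by the doubling argument of~\cite{pqs} and the Liouville theorem of~\cite{sz}. In that case, therefore, our results apply to every sequence of positive bound states.
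\end{remark}

We fix an admissible sequence, and often write $\eps$ for $\eps_h$. The densities of mass, energy, stress and force are $w_h:=M_h^{-1}u_h^p$ and
\begin{align*}
e_h&:=M_h^{-1}\Big(\frac{\eps^p}{p}\alpha|\nabla u_h|^p+\frac1pVu_h^p-KF(u_h)\Big),\\
S_h&:=e_hI-M_h^{-1}\eps^p\alpha|\nabla u_h|^{p-2}\nabla u_h\otimes\nabla u_h,\\
G_h&:=M_h^{-1}\Big(\frac{\eps^p}{p}|\nabla u_h|^p\nabla\alpha+\frac1pu_h^p\nabla V-F(u_h)\nabla K\Big).
\end{align*}
The solutions are of class $C^1$ by~\cite{tolks}. Hence the Pucci--Serrin identity for locally Lipschitz solutions (\cite{dms}, see also~\cite[Theorem 2.5]{ss}) applies. It states that $\dvg S_h=G_h$, that is,
\begin{equation}
\label{ps}
\int(S_h:D\xi+G_h\cdot\xi)\,dx=0\quad\text{for all $\xi\in C^1_c(\Omega,\R^n)$}.
\end{equation}

\begin{lemma}
\label{basic}
Let $Z\subset\Omega$ be compact, and let $h$ be large.
\begin{itemize}
\item[(i)] On $Z$ we have $\eps|\nabla u_h|\leq Cu_h$ and $|e_h|+|S_h|+|G_h|\leq Cw_h$. The functions $u_h(x+\eps\,\cdot)$, $x\in Z$, are bounded in $C^{1,\gamma}(B_1)$ for some $\gamma>0$.
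\item[(ii)] For every $\varphi\in C_c^1(\Omega)$ supported in $Z$,
\[
\Big|\int\varphi\big(\eps^p\alpha|\nabla u_h|^p+Vu_h^p-Kf(u_h)u_h\big)dx\Big|\leq C\eps\int|\nabla\varphi|u_h^p\,dx.
\]
\item[(iii)] Fix $\delta>0$ such that $Kf(s)s\leq\frac12Vs^p$ on $Z\times[0,\delta]$. If in addition $\varphi\geq0$ and $u_h\leq\delta$ on $\supp\varphi$, then $\int\varphi w_h\leq C\eps\int|\nabla\varphi|w_h$.
\end{itemize}
\end{lemma}
\begin{proof}
For $x\in Z$, the function $v=u_h(x+\eps\,\cdot)/u_h(x)$ is a positive solution in $B_8$ of an equation $-\dvg(a|\nabla v|^{p-2}\nabla v)=bv^{p-1}$. By~\eqref{hypf} and~\eqref{bounds}, the functions $a$, $1/a$, $\nabla a$ and $b$ are uniformly bounded. The Harnack inequality~\cite{trud} bounds $v$ in $B_2$, and then \cite{tolks} bounds $v$ in $C^{1,\gamma}(B_1)$. This gives (i). Testing the equation with $\varphi u_h$ gives (ii), and (iii) follows from (ii).
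\end{proof}

By (ii) and~\eqref{hypf}, $\int\varphi e_h\geq(\frac1p-\frac1\vartheta)\int\varphi Vw_h-o(1)$ for each fixed $\varphi\geq0$. Together with (i), this shows that along a subsequence
\begin{equation}
\label{limits}
e_h\,dx\wto\mu,\qquad w_h\,dx\wto w\mu,\qquad S_h\,dx\wto S\mu,\qquad G_h\,dx\wto G\mu,
\end{equation}
where $\mu$ is a nonnegative Radon measure and $w,1/w,S,G$ are locally bounded Borel functions. From now on \eqref{limits} is understood. Passing to the limit in~\eqref{ps}, we get
\begin{equation}
\label{balance}
\int(S:D\xi+G\cdot\xi)\,d\mu=0\quad\text{for all $\xi\in C^1_c(\Omega,\R^n)$}.
\end{equation}

\begin{definition}
We call $\supp\mu$ the \emph{concentration set} of the sequence, and $\dm:=\tr S$ its \emph{dimension function}. Equivalently,
\begin{equation}
\label{kinetic}
M_h^{-1}\eps^p\alpha|\nabla u_h|^p\,dx\wto(n-\dm)\mu.
\end{equation}
\end{definition}

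Finally, for $z\in\Omega$ and $m\geq1$, we denote by $\mathcal B_m(z)$ the set of bounded positive solutions $U\in W^{1,p}(\R^m)$ of
\[
-\alpha(z)\Delta_pU+V(z)U^{p-1}=K(z)f(U)\quad\text{in $\R^m$},
\]
and we write
\[
I_z(U):=\int_{\R^m}\Big(\frac{\alpha(z)}p|\nabla U|^p+\frac{V(z)}pU^p-K(z)F(U)\Big).
\]

\subsection{The sign of the stress tensor}

The flux of the stress through a hyperplane is the quantity which appears in Hamiltonian identities~\cite{gui}. We show that, up to small errors, it has a sign. The use of a one-dimensional deformation of level sets was suggested to us by Brock's continuous symmetrization~\cite{brock}.

\begin{proposition}
\label{tension}
Let $Z\subset\Omega$ be compact. For all large $h$, all unit vectors $\nu$, and all nonnegative $\varphi\in C^1_c(\Omega)$ supported in $Z$,
\begin{equation}
\label{tensioneq}
\int\varphi\,S_h\nu\cdot\nu\,dx\geq-C\int\big(\eps|\nabla\varphi|+\sqrt\eps\,\varphi\big)w_h\,dx.
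\end{equation}
\end{proposition}
\begin{proof}
By Fubini's theorem it is enough to prove the inequality on each hyperplane orthogonal to $\nu$. Choose coordinates $(t,y)\in\R\times\R^{n-1}$ in which this hyperplane is $\{t=0\}$, and set
\[
v(t,y):=u_h(\eps t,\eps y),\qquad\omega(y):=\varphi(0,\eps y),\qquad\ell:=\eps^{-1/2}.
\]
Let $D$ be the open unit neighbourhood of $\supp\omega$. By Lemma~\ref{basic}, applied in a compact neighbourhood of $Z$, we have $|\nabla v|\leq Cv$ on $[-\ell,\ell]\times\overline D$.

\smallskip\noindent
\emph{Step 1: freezing the variable $t$.} Put $a(y):=\alpha(0,\eps y)$ and
\[
W(y,s):=\frac1pV(0,\eps y)s^p-K(0,\eps y)F(s)+C_0\sqrt\eps\,s^p.
\]
We multiply the equation of $v$ by $a(y)/\alpha(\eps t,\eps y)$. For $|t|<\ell$ this factor is $1+O(\sqrt\eps)$ and its gradient is $O(\eps)$, while $V$ and $K$ differ by $O(\sqrt\eps)$ from their values at $t=0$. Since $|\nabla v|^{p-1}+f(v)\leq Cv^{p-1}$, for a suitable constant $C_0$ we obtain
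\begin{equation}
\label{super}
-\dvg\big(a(y)|\nabla v|^{p-2}\nabla v\big)+W_s(y,v)\geq0
\end{equation}
weakly in $(-\ell,\ell)\times D$. This inequality is invariant under translations and reflections in $t$. Moreover, $pW\geq sW_s$ by~\eqref{hypf}.

\smallskip\noindent
\emph{Step 2: a monotone supersolution.} Define the Lipschitz function
\[
m(r,y):=\min_{|t|\leq r}v(t,y),\qquad0\leq r\leq\ell.
\]
We claim that $m$ satisfies~\eqref{super} in the variables $(r,y)\in(0,\ell)\times D$. If $b/2<r<b\leq\ell$, then $[-r,r]=[r-b,r]\cup[-r,b-r]$, and hence
\begin{equation}
\label{envelope}
m(r,y)=\min_{0\leq\sigma\leq b}\ \min\{v(r-\sigma,y),\,v(\sigma-r,y)\}.
\end{equation}
So $m$ is locally the uniform limit of minima of finitely many equi-Lipschitz supersolutions. The claim now follows from two standard facts.

First, the minimum of two Lipschitz supersolutions $z_1,z_2$ is a supersolution. Indeed, given a test function $\phi\geq0$, test the two inequalities with $\phi\eta$ and $\phi(1-\eta)$, where $\eta=\min\{1,(z_2-z_1)^+/\sigma\}$. Add them, discard the term containing $\nabla\eta$ by monotonicity, and let $\sigma\to0$. Second, a uniform limit $z$ of equi-Lipschitz supersolutions $z_i$ is a supersolution. Indeed, testing with $\phi\,(z-z_i+\|z-z_i\|_\infty)$ gives
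\[
\int\phi\,a\big(|\nabla z_i|^{p-2}\nabla z_i-|\nabla z|^{p-2}\nabla z\big)\cdot\nabla(z_i-z)\to0,
\]
so that $\nabla z_i\to\nabla z$ locally in measure.

At a point of differentiability, $m$ has the same gradient as any function which attains the minimum in~\eqref{envelope}. Thus for a.e.\ $(r,y)$ there is $t\in[-r,r]$ with
\begin{equation}
\label{jet}
(m,\,m_r,\,\nabla_ym)(r,y)=(v,\,-|v_t|,\,\nabla_yv)(t,y).
\end{equation}
In particular $|\nabla m|\leq Cm$. Writing $v_0=v(0,\cdot)$, we have $0<m\leq v_0$, and
\begin{equation}
\label{variation}
\int_0^\ell|\nabla m|^{p-1}|m_r|\,dr\leq-C\int_0^\ell m^{p-1}m_r\,dr\leq Cv_0^p .
\end{equation}

\smallskip\noindent
\emph{Step 3: the Hamiltonian of $m$ almost decreases.} Set
\[
H(r):=\int\omega\Big(\frac ap|\nabla m|^p+W(y,m)-a|\nabla m|^{p-2}m_r^2\Big)dy.
\]
Let $\chi\in C^1_c(0,\ell)$ with $0\leq\chi\leq1$. We test the inequality for $m$ with $\chi(r)\omega(y)m^\sigma$, where $m^\sigma=(m(r-\sigma,y)-m(r,y))/\sigma\geq0$. By convexity,
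\[
|\nabla m|^{p-2}\nabla m\cdot\nabla m^\sigma\leq\frac{|\nabla m|^p(r-\sigma,y)-|\nabla m|^p(r,y)}{p\sigma}.
\]
We move this difference quotient onto $\chi$ and let $\sigma\to0^+$. Since $m^\sigma\to-m_r$ boundedly a.e., and $W_s(y,m)m_r=\partial_rW(y,m)$, we find
\begin{equation}
\label{monotone}
\int\chi'H\,dr\geq\iint\chi\,a|\nabla m|^{p-2}m_r\nabla_ym\cdot\nabla\omega\geq-C\int|\nabla\omega|v_0^p\,dy,
\end{equation}
where the last step uses~\eqref{variation}.

Fix $\kappa\in C^1_c(\frac12,1)$ with $\kappa\geq0$ and $\int\kappa=1$, and put $\kappa_\sigma(r)=\sigma^{-1}\kappa(r/\sigma)$. We take $\chi'=\kappa_\sigma-\kappa_\ell$ in~\eqref{monotone} and let $\sigma\to0$. By~\eqref{jet} and the continuity of $\nabla v$,
\begin{equation}
\label{start}
\int\omega\Big(\frac ap|\nabla v|^p+W(y,v)-a|\nabla v|^{p-2}v_t^2\Big)\Big|_{t=0}dy\geq\int\kappa_\ell H\,dr-C\int|\nabla\omega|v_0^p\,dy.
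\end{equation}

\smallskip\noindent
\emph{Step 4: the Hamiltonian is almost nonnegative for large $r$.} We test the inequality for $m$ with $\kappa_\ell\,\omega\,m$. Using $pW\geq sW_s$ and $m|\nabla m|^{p-1}\leq Cv_0^p$, we get
\[
\iint\kappa_\ell\,\omega\Big(\frac ap|\nabla m|^p+W(y,m)\Big)\geq-C\int\Big(\frac\omega\ell+|\nabla\omega|\Big)v_0^p\,dy.
\]
Since $\kappa_\ell\leq C/\ell$, estimate~\eqref{variation} also gives
\[
\iint\kappa_\ell\,\omega\,a|\nabla m|^{p-2}m_r^2\leq\frac C\ell\int\omega v_0^p\,dy.
\]
Hence the right-hand side of~\eqref{start} is at least $-C\int(\sqrt\eps\,\omega+|\nabla\omega|)v_0^p$. The integrand on its left-hand side is $\omega\,(M_hS_h\nu\cdot\nu+C_0\sqrt\eps\,v_0^p)$. As $|\nabla\omega|\leq\eps|\nabla\varphi|$, the proof is complete.
\end{proof}

Letting $h\to\infty$ in~\eqref{tensioneq} and in the obvious inequality $S_h\leq e_hI$, we obtain
\begin{equation}
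\label{between}
0\leq S\leq I\quad\text{$\mu$-a.e.}
\end{equation}

\begin{remark}
The positivity of the solutions is essential. If $v$ is a sign-changing periodic solution of $-v''+v=v^3$, then for $u_h=v(x_1/\eps_h)$ and $M_h=1$ the first diagonal entry of $S_h$ is a negative constant.
\end{remark}

\subsection{Convex test functions}

Our tensors are nonnegative only up to an error, so we need test functions with bounded Hessian. We use the following facts on Aleksandrov solutions of $\det D^2\phi=g$ in a ball of $\R^k$, with $0\leq g\in L^1$ and zero boundary values~\cite[Chapter 1]{gut}. The convex solution exists and is unique, the comparison principle holds, $\|\phi\|_\infty\leq C\|g\|_1^{1/k}$, and Monge--Amp\`ere measures converge weakly under uniform convergence.

\begin{lemma}
\label{convex}
Let $B\subset\R^k$ be a closed ball, let $E\subset B$ be compact, and let $\eta>|E|$. There is $\psi\in C^\infty(\R^k)$ such that
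\[
0\leq D^2\psi\leq I\ \text{ in $\R^k$},\qquad\Delta\psi\geq\tfrac12\ \text{ on $E$},\qquad|\nabla\psi|\leq C\eta^{1/k}\ \text{ on $B$},
\]
where $C$ depends only on $k$.
\end{lemma}
\begin{proof}
By scaling, let $B=\overline B_1$. We may assume that $\eta$ is small, since otherwise $|x|^2/2$ will do. Choose an open set $O$ with $E\subset O\subset B_2$, and $g\in C_c(\R^k,[0,1])$ with $g=1$ on $O$ and $\int g\leq\eta$. We first solve
\begin{equation}
\label{ma}
\det D^2\phi=g(x+\nabla\phi(x))\ \text{ in $B_4$},\qquad\phi=0\ \text{ on $\partial B_4$}.
\end{equation}
The convex functions with $\frac12(|x|^2-16)\leq\phi\leq0$ are $4$-Lipschitz and form a compact convex subset of $C(\overline B_4)$. To each of them associate the Aleksandrov solution with right-hand side $g(x+\nabla\phi(x))$. This map preserves the set, by comparison. It is continuous, by uniqueness and because uniform convergence of convex functions implies a.e.\ convergence of the gradients. Schauder's theorem gives a solution $\phi$ of~\eqref{ma}.

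The map $x\mapsto x+\nabla\phi(x)$ does not decrease distances, so the right-hand side of~\eqref{ma} has integral at most $\eta$. Hence $\|\phi\|_\infty\leq C\eta^{1/k}$, and the subgradients of $\phi$ at points of $B_3$ obey the same bound. Consider the Moreau envelope
\[
\psi_0(z):=\min_{x\in\overline B_4}\Big(\phi(x)+\frac12|x-z|^2\Big).
\]
It is of class $C^{1,1}$, with $0\leq D^2\psi_0\leq I$. The minimum is attained at $J(z)=z-\nabla\psi_0(z)$, and $J^{-1}(x)=x+\partial\phi(x)$ for $x\in B_4$. If $z\in B_2$, then $|z-J(z)|^2\leq2\|\phi\|_\infty<1$. Thus $J(z)\in B_3$ and $|\nabla\psi_0(z)|\leq C\eta^{1/k}$.

We claim that $\Delta\psi_0\geq\frac12$ a.e.\ in $O$. If not, there is a compact $Y\subset O$ with $|Y|>0$, at whose points $\nabla\psi_0$ is differentiable and $0\leq D^2\psi_0<\frac12I$. For $z\in Y$ the matrix $DJ(z)$ is invertible, so the convex set $J^{-1}(J(z))$ reduces to $\{z\}$. Therefore $J$ is injective on $Y$, we have $\partial\phi(J(z))=\{\nabla\psi_0(z)\}$, and the right-hand side of~\eqref{ma} equals $1$ on $J(Y)$. The equation then says that $|\nabla\psi_0(Y)|=|J(Y)|$. But the area formula gives
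\[
|\nabla\psi_0(Y)|\leq\int_Y\det D^2\psi_0<\int_Y\det(I-D^2\psi_0)=|J(Y)|.
\]
This proves the claim, and we take for $\psi$ a mollification of $\psi_0$.
\end{proof}

We call \emph{projection} a linear map $\pi\colon\R^n\to\R^k$ with $\pi\pi^{\top}=I$, and we list the eigenvalues $\lambda_1,\lambda_2,\dots$ of a symmetric matrix in decreasing order. If $A\geq0$ is an $n\times n$ matrix and $\psi$ is as in Lemma~\ref{convex}, then
\begin{equation}
\label{pairing}
A:D^2(\psi\circ\pi)\geq\tfrac12\lambda_k(\pi A\pi^\top)\,\mathbf 1_{\pi^{-1}(E)}.
\end{equation}
Moreover, with the maximum taken over the coordinate projections,
\begin{equation}
\label{binet}
\lambda_k(A)\leq\binom nk\max_\pi\lambda_k(\pi A\pi^\top).
\end{equation}
Indeed, $A\geq\lambda_k(A)QQ^\top$, where the columns of $Q$ are the first $k$ orthonormal eigenvectors. By the Cauchy--Binet formula, $\det(\pi QQ^\top\pi^\top)\geq\binom nk^{-1}$ for some $\pi$, and the eigenvalues of this matrix lie in $[0,1]$.

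The next lemma is a simple case of the results of Arroyo-Rabasa, De Philippis, Hirsch and Rindler~\cite{adhr}.

\begin{lemma}
\label{null}
Let $Y\subset\Omega$ be compact, and suppose that $|\pi(Y)|=0$ for a dense set of projections $\pi\colon\R^n\to\R^k$. Then $\dm\leq k-1$ $\mu$-a.e.\ on $Y$.
\end{lemma}
\begin{proof}
Fix such a $\pi$, and a nonnegative $\zeta\in C^1_c(\Omega)$ equal to $1$ on $Y$. Apply Lemma~\ref{convex} with $E=\pi(Y)$, $B\supset\pi(\supp\zeta)$ and any $\eta>0$, and take $\xi=\zeta\nabla(\psi\circ\pi)$ in~\eqref{balance}. By~\eqref{pairing} we get $\int_Y\lambda_k(\pi S\pi^\top)\,d\mu\leq C\eta^{1/k}$, so the integral vanishes. Using a countable dense set of projections, we deduce that $\rank S\leq k-1$ a.e.\ on $Y$. Finally, $\dm\leq\rank S$ by~\eqref{between}.
\end{proof}

We now use Lemma~\ref{convex} before passing to the limit. The set where $u_h$ is not small is covered by about $\eps^{-n}M_h$ balls of radius $\eps$. Its projections may therefore be small even when $\mu$ is spread over an open set.

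\begin{proposition}
\label{density}
Let $1\leq k\leq n$, and assume that $\Lambda:=\limsup_h\eps_h^{k-n}M_h$ is finite. Then $\dm(x_0)\leq k-1$ at $\mu$-a.e.\ point $x_0$ such that $\Lambda\,r^{-k}\mu(B_r(x_0))\to0$ as $r\to0$.
\end{proposition}
\begin{proof}
Let $Z\subset\Omega$ be a compact neighbourhood of $x_0$. Write $B_r=B_r(x_0)$, with $r\leq1$ and $\overline B_{2r}\subset Z$. Let $\zeta\in C^1_c(B_r,[0,1])$ satisfy $\zeta=1$ on $\overline B_{r/2}$ and $|\nabla\zeta|\leq3/r$. We will prove that, for every $R\geq1$,
\begin{equation}
\label{key}
\int\zeta\,(\dm-k+1)\,d\mu\leq C\Big[\frac1R+R\Big(\frac{\Lambda\,\mu(\overline B_{2r})}{r^k}\Big)^{1/k}\Big]\mu(\overline B_{2r}),
\end{equation}
with $C$ independent of $r$ and $R$.

Take $h$ so large that $\sqrt\eps\leq1/R$ and $3R\eps<r$. Let $\rho$ be a standard mollifier at scale $R\eps$, and let $\bar e,\bar S,\bar G$ be the convolutions of $e_h,S_h,G_h$ with $\rho$. Denote by $\hat w(x)$ the mean of $w_h$ over $B_{R\eps}(x)$, and put $m_h:=\int_{B_{2r}}w_h$. Then
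\[
|\bar S|+|\bar G|\leq C\rho*w_h\leq C\hat w\ \text{ in $\overline B_r$},\qquad\int_{B_r}\hat w\leq m_h.
\]
Proposition~\ref{tension} with $\varphi=\rho(x-\cdot)$ gives a constant $C_1$ such that
\[
A:=\bar S+\frac{C_1}R\hat wI\geq0\quad\text{in $\overline B_r$}.
\]
Since $\bar S\leq\bar eI$ and $\bar S\leq A$, we have
\begin{equation}
\label{trace}
\tr\bar S-(k-1)\bar e\leq\sum_{i\geq k}\lambda_i(\bar S)\leq n\lambda_k(A).
\end{equation}

Let $\delta$ be as in Lemma~\ref{basic}(iii), and let $E_h$ be the compact set of points of $\overline B_r$ at distance at most $R\eps$ from $\{u_h\geq\delta\}$. On $\overline B_r\setminus E_h$, that lemma gives $\rho*w_h\leq C\hat w/R$, and so $\lambda_k(A)\leq C\hat w/R$.

Next, choose a maximal $2\eps$-separated subset of $\{u_h\geq\delta\}\cap\overline B_{r+R\eps}$. By Lemma~\ref{basic}(i), $u_h\geq c\delta$ in the ball of radius $\eps$ around each of its points. Hence it has at most $C\eps^{-n}M_hm_h$ points. The concentric balls of radius $3R\eps$ cover $E_h$. Therefore, for each coordinate projection $\pi\colon\R^n\to\R^k$,
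\[
|\pi(E_h)|<\eta_h:=CR^k\eps^{k-n}M_hm_h.
\]
Let $\psi_\pi$ be given by Lemma~\ref{convex} for $\pi(E_h)\subset\pi(\overline B_r)$ and $\eta_h$, and put $\Psi=\sum_\pi\psi_\pi\circ\pi$. We use~\eqref{pairing} and~\eqref{binet} on $E_h$, and the previous bound outside $E_h$. Since $0\leq D^2\Psi\leq CI$, we obtain
\[
\lambda_k(A)\leq\frac CR\hat w+CA:D^2\Psi\leq\frac {C'}R\hat w+C\bar S:D^2\Psi\quad\text{in $B_r$}.
\]
On the other hand, $\dvg\bar S=\bar G$ by~\eqref{ps}, so that
\[
\int\zeta\,\bar S:D^2\Psi=-\int(\bar S\nabla\zeta+\zeta\bar G)\cdot\nabla\Psi\leq\frac Cr\,\eta_h^{1/k}m_h.
\]
Multiply~\eqref{trace} by $\zeta$, integrate, and let $h\to\infty$. As $\limsup m_h\leq C\mu(\overline B_{2r})$, this proves~\eqref{key}.

For $\mu$-a.e.\ $x_0$ there are radii $r_i\to0$ with $0<\mu(\overline B_{2r_i})\leq4^{n+1}\mu(\overline B_{r_i/2})$. Indeed, otherwise $\mu(B_r)=o(r^n)$, which happens only on a $\mu$-null set. Suppose also that $x_0$ is a Lebesgue point of $\dm$ with respect to $\mu$, that $\dm(x_0)>k-1$, and that $\Lambda r^{-k}\mu(B_r)\to0$. Divide~\eqref{key} by $\mu(\overline B_{r/2})$ and let $r=r_i\to0$. We get $\dm(x_0)-k+1\leq C/R$ for every $R$, a contradiction.
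\end{proof}

\subsection{Necessary conditions on the concentration set}

We come to the main result of the paper.

\begin{theorem}
\label{mainth}
Let $(u_h)$ be an admissible sequence with normalization $(M_h)$, let $\mu,S,G$ be as in~\eqref{limits}, and let $1\leq k\leq n$ be an integer.
\begin{itemize}
\item[(a)] We have $0\leq S\leq I$ $\mu$-a.e., and $\dvg(S\mu)=G\mu$.
\vskip3pt
\item[(b)] The measure $\mu\res\{\dm>k-1\}$ vanishes on $\Ha^k$-null sets. If $M_h=o(\eps_h^{n-k})$, it vanishes identically.
\end{itemize}
Assume now that $k\leq n-1$ and $M_h=\eps_h^{n-k}$.
\begin{itemize}
\item[(c)] We have $\dm\leq k$ $\mu$-a.e., and
\[
\mu\res\{\dm>k-1\}=\Theta\,\Ha^k\res\Gamma
\]
for a countably $k$-rectifiable set $\Gamma$ and a positive function $\Theta$. At a.e.\ $x\in\Gamma$, the range of $S(x)$ is the approximate tangent plane $T_x\Gamma$.
\vskip3pt
\item[(d)] At $\mu$-a.e.\ point $x$ with $\dm(x)=k$, we have $S(x)=\Pi_{T_x\Gamma}$ and
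\[
\Theta(x)=\sum_{i=1}^NI_x(U^i)\quad\text{for some $N\geq1$ and $U^1,\dots,U^N\in\mathcal B_{n-k}(x)$}.
\]
\end{itemize}
\end{theorem}
\begin{proof}
Assertion (a) consists of~\eqref{between} and~\eqref{balance}. The first part of (b) follows from Lemma~\ref{null} and inner regularity. The second is Proposition~\ref{density} with $\Lambda=0$.

We turn to (c). Assertion (b) with $k+1$ in place of $k$ gives $\dm\leq k$. By Proposition~\ref{density}, $\mu$ has positive upper $k$-dimensional density at $\mu$-a.e.\ point of $\{\dm>k-1\}$. Up to a $\mu$-null set, this set is therefore $\sigma$-finite for $\Ha^k$, and splits into a countably rectifiable part and a purely unrectifiable part \cite[Theorems 6.9 and 15.6]{mattila}. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{mattila}, almost every projection of the second part has measure zero. So this part is $\mu$-null, by Lemma~\ref{null}. In view of (b), we obtain the stated representation.

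At $\mu$-a.e.\ $x_0\in\Gamma$, the set $\Gamma$ has density one with respect to $\mu$, the functions $S$ and $w$ have a Lebesgue point, and
\begin{equation}
\label{blowup}
r^{-k}\mu(x_0+r\,\cdot)\wto\Theta(x_0)\,\Ha^k\res T\quad\text{as $r\to0$},\qquad T=T_{x_0}\Gamma
\end{equation}
(see \cite[\S11]{simon}). Blowing up~\eqref{balance}, we find $\int_TS(x_0):D\xi\,d\Ha^k=0$ for all $\xi\in C^1_c(\R^n,\R^n)$. The choice $\xi=\varphi(x)(x\cdot\nu)\nu$ with $\nu\perp T$ gives $S(x_0)\nu\cdot\nu=0$. Thus the range of $S(x_0)$ lies in $T$. It equals $T$ because $\rank S\geq\dm>k-1$. This proves (c).

To prove (d), fix such a point with $\dm(x_0)=k$. Then $S(x_0)=\Pi_T$ by (a). Take coordinates $x=(y,z)\in\R^k\times\R^{n-k}$ with $x_0=0$ and $T=\{z=0\}$, and write $\Theta=\Theta(x_0)$. We argue by slicing, as is done for harmonic maps in~\cite{lr}.

\smallskip\noindent
\emph{Step 1: blow-up.} Let $r_j\to0$. Given indices $h_j$, put $\tilde e_j(x)=r_j^{n-k}e_{h_j}(r_jx)$, and define $\tilde S_j$ and $\tilde w_j$ in the same way. By~\eqref{limits} and~\eqref{blowup}, we can choose $h_j\to\infty$ so that $\tau_j:=\eps_{h_j}/r_j\to0$ and
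\[
(\tilde e_j,\tilde S_j,\tilde w_j)\,dx\wto(1,\Pi_T,w(x_0))\,\Theta\,\Ha^k\res T.
\]
By~\eqref{ps}, $|\dvg\tilde S_j|\leq Cr_j\tilde w_j$. The matrix $N_j:=\tilde e_jI-\tilde S_j$ is nonnegative, has rank at most one, and is bounded in $L^1_{\rm loc}$. The nonnegative functions $N_j:\Pi_T$ tend to zero weakly, hence in $L^1_{\rm loc}$. Consequently
\begin{equation}
\label{tilt}
b_j:=|N_j\Pi_T|=(\tr N_j)^{1/2}(N_j:\Pi_T)^{1/2}\to0\quad\text{in $L^1_{\rm loc}(\R^n)$}.
\end{equation}

\smallskip\noindent
\emph{Step 2: most slices have energy close to $\Theta$.} Fix $\chi\in C^1_c(\{|z|<2\},[0,1])$ with $\chi=1$ for $|z|\leq1$, and set $E_j(y):=\int\chi(z)\tilde e_j(y,z)\,dz$. These functions are bounded in $L^1_{\rm loc}(\R^k)$ and tend to $\Theta$ as distributions. We test $\dvg\tilde S_j$ with $\chi(z)\phi(y)$, where $\phi$ takes values in $T$. By~\eqref{tilt},
\[
\nabla E_j=\dvg X_j+Y_j,\qquad X_j,Y_j\to0\ \text{ in $L^1_{\rm loc}(\R^k)$},
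\]
with $X_j,Y_j$ continuous. It follows that $E_j\to\Theta$ locally in measure. This is a form of Allard's constancy lemma~\cite{allard}, and we recall the argument. For $\zeta\in C_c^\infty(\R^k)$,
\[
\zeta(E_j-\Theta)=\Delta^{-1}\dvg\dvg(\zeta X_j)+\Delta^{-1}\dvg Y_j',
\]
where $Y_j'=\zeta Y_j-X_j\nabla\zeta+(E_j-\Theta)\nabla\zeta$. The first term tends to zero in measure, by the weak $L^1$ estimate for singular integrals. The fields $Y_j'$ are bounded in $L^1$, are supported in a fixed compact set, and tend to zero weakly$^*$. The second term is their convolution with a locally integrable kernel, so it tends to zero in $L^1_{\rm loc}$.

\smallskip\noindent
\emph{Step 3: the profiles on a good slice.} By Step 2, \eqref{tilt} and Chebyshev's inequality, there are points $y_j$ with $|y_j|<1$ such that $E_j(y_j)\to\Theta$ and
\begin{gather*}
\int_{|z|<3}\tilde w_j(y_j,z)\,dz\leq C,\qquad\int_{\frac12<|z|<3}\tilde w_j(y_j,z)\,dz\to0,\\
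\tau_j^{-k}\int_{|y-y_j|<\tau_j}\int_{|z|<3}b_j\,dz\,dy\to0.
\end{gather*}
On $Q_j=\{|y|<1,\ \tau_j|z|<3\}$ define $U_j(y,z):=u_{h_j}(r_jy_j+\eps_{h_j}y,\,\eps_{h_j}z)$. It solves the equation with $\eps=1$ and with coefficients which converge uniformly to their values at $x_0$. Since $|\nabla U_j|\leq CU_j$, the values $U_j(y,z)$ and $U_j(0,z)$ are comparable. The choice of $y_j$ thus gives
\begin{equation}
\label{slice}
\int_{Q_j}U_j^p\leq C,\quad\int_{Q_j\cap\{\tau_j|z|>\frac12\}}U_j^p\to0,\quad\int_{Q_j}|\nabla U_j|^{p-1}|\nabla_yU_j|\to0.
\end{equation}

Let $\delta$ be as in Lemma~\ref{basic}(iii) for a neighbourhood of $x_0$, and let $A_j$ be the set of points $z$ with $\tau_j|z|\leq2$ and $\sup_{|y|<1}U_j(y,z)\geq\delta$. The unit ball around any such point contributes at least $c\delta^p$ to $\int U_j^p$. By~\eqref{slice}, $A_j$ lies in $\{\tau_j|z|\leq\frac34\}$ for large $j$, and is covered by a bounded number of unit balls. Passing to a subsequence, we find $N\geq0$, $\varrho_0>0$ and points $z_j^1,\dots,z_j^N\in A_j$ with diverging mutual distances, such that $A_j\subset\bigcup_iB_{\varrho_0}(z_j^i)$.

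By Lemma~\ref{basic}(i), we may assume that $U_j(y,z_j^i+z)\to U^i$ in $C^1_{\rm loc}(\{|y|<1\})$, with $U^i>0$. By~\eqref{slice}, $U^i$ does not depend on $y$ and lies in $L^p(\R^{n-k})$. Since also $|\nabla U^i|\leq CU^i$, we have $U^i\in\mathcal B_{n-k}(x_0)$.

\smallskip\noindent
\emph{Step 4: no energy lies between the profiles.} For $\varrho>\varrho_0$ and large $j$, the function
\[
\phi_j(z):=\chi(\tau_jz)-\sum_{i=1}^N\chi\Big(\frac{z-z_j^i}\varrho\Big)
\]
is nonnegative, and $U_j\leq\delta$ wherever $\phi_j\neq0$. Fix a nontrivial nonnegative $\zeta\in C^1_c(\{|y|<1\})$, and test the equation of $U_j$ with $\zeta(y)\phi_j(z)U_j$. This gives
\[
\int\zeta\phi_jU_j^p\leq C\Big(\tau_j+\frac1\varrho\Big)\int_{Q_j}U_j^p+C\int_{Q_j}U_j|\nabla U_j|^{p-2}|\nabla_yU_j|.
\]
The last integral tends to zero by~\eqref{slice} and H\"older's inequality, because
\[
\big(|\nabla U_j|^{p-2}|\nabla_yU_j|\big)^{p/(p-1)}\leq|\nabla U_j|^{p-1}|\nabla_yU_j|.
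\]
Hence $\limsup_j\int\phi_jU_j(0,z)^p\,dz\leq C/\varrho$. Now $E_j(y_j)$ is the integral over $\{y=0\}$ of $\chi(\tau_jz)$ times the energy density of $U_j$, whose absolute value is at most $CU_j^p$. Letting first $j\to\infty$ and then $\varrho\to\infty$, we obtain $\Theta=\sum_iI_{x_0}(U^i)$. Finally, $N\geq1$ because $\Theta>0$.
\end{proof}

\begin{remark}
The thresholds in the theorem are optimal. Let $p=2$, let the coefficients be constant, and let $f$ be a subcritical power. A ground state in $\R^{n-k}$, rescaled and extended trivially to $\R^n$, has $M_h=\eps_h^{n-k}$ and $S=\Pi_T$ for a $k$-plane $T$. So $o$ cannot be replaced by $O$ in (b). Next let $m=n-k+1\geq2$, and take a least energy solution on the cubic $m$-dimensional torus of side $\eps^{1/m}$, again extended to $\R^n$. Its energy per unit volume is of order $\eps^{m-1}=\eps^{n-k}$, and $\mu$ is a positive multiple of Lebesgue measure. The solution is invariant in $k-1$ directions, so $\dm\geq k-1$. Thus rectifiability may fail on $\{\dm=k-1\}$.
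\end{remark}

For power nonlinearities the force $G$ is determined by $\dm$, and Theorem~\ref{mainth} takes a geometric form. Recall from~\cite{simon} that a $j$-varifold $\Va$ in $\Omega$ is a Radon measure on the pairs $(x,T)$, where $x\in\Omega$ and $T$ is a $j$-dimensional subspace of $\R^n$. Its projection on $\Omega$ is denoted by $\|\Va\|$, and $\dvg_T\xi=\Pi_T:D\xi$.

\begin{theorem}
\label{power}
Let $f(s)=s^{q-1}$ with $q>p$, and let $(u_h)$ be an admissible sequence with normalization $(M_h)$. There are varifolds $\Va_0,\dots,\Va_n$, of dimensions $0,\dots,n$, such that
\[
\Sigma_j\|\Va_j\|=(1-|\dm-j|)^+\mu,\qquad\text{and hence}\qquad\mu=\sum_{j=0}^n\Sigma_j\|\Va_j\|.
\]
They have the following properties.
\begin{itemize}
\item[(a)] The stationarity condition~\eqref{mixed} holds, and $\|\Va_j\|$ vanishes on $\Ha^j$-null sets.
\vskip3pt
\item[(b)] If $M_h=o(\eps_h^{n-k})$ with $1\leq k\leq n$, then $\Va_j=0$ for $j\geq k$. In particular, if $M_h=o(\eps_h^{n-1})$, the concentration set consists of critical points of $\Sigma_0$.
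\vskip3pt
\item[(c)] If $M_h=\eps_h^{n-k}$ with $1\leq k\leq n-1$, then $\Va_j=0$ for $j>k$, and $\Va_k$ is rectifiable.
\end{itemize}
\end{theorem}
\begin{proof}
From Lemma~\ref{basic}(ii), the definition of $e_h$ and~\eqref{kinetic}, we get
\begin{equation}
\label{partition}
\frac{Ku_h^q}{qM_h}\,dx\wto\frac p{q-p}\,\mu,\qquad\frac{Vu_h^p}{pM_h}\,dx\wto\theta_\dm\,\mu.
\end{equation}
Therefore
\begin{equation}
\label{force}
G=\frac{n-\dm}p\,\frac{\nabla\alpha}\alpha+\theta_\dm\frac{\nabla V}V-\frac p{q-p}\,\frac{\nabla K}K=(\nabla\log\Sigma_t)\big|_{t=\dm}.
\end{equation}
Choose a Borel orthonormal basis of eigenvectors $\nu_1(x),\dots,\nu_n(x)$ of $S(x)$. The eigenvalues $\lambda_i$ lie in $[0,1]$. Put $s_0=0$ and $s_i=\lambda_1+\dots+\lambda_i$. For $t\in[0,1)$, let $T(x,t)$ be the span of those $\nu_i(x)$ for which $[s_{i-1},s_i)$ meets $t+\Z$. Each $\nu_i$ is selected for a set of $t$ of measure $\lambda_i$, so that
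\[
\int_0^1\Pi_{T(x,t)}\,dt=S(x),\qquad\int_0^1\dim T(x,t)\,dt=\dm(x).
\]
Moreover, $\dim T(x,t)$ is the number of points of $t+\Z$ in $[0,\dm(x))$. It equals $j$ on a set of measure $(1-|\dm(x)-j|)^+$. Define
\[
\int\phi\,d\Va_j:=\int_\Omega\int_{\{t:\,\dim T(x,t)=j\}}\frac{\phi(x,T(x,t))}{\Sigma_j(x)}\,dt\,d\mu(x).
\]
Since $\nabla\log\Sigma_j$ is affine in $j$, identity~\eqref{mixed} is a restatement of~\eqref{balance} and~\eqref{force}.

The measure $\|\Va_j\|$ is carried by $\{\dm>j-1\}$, and $T(x,t)$ is contained in the range of $S(x)$. The other assertions on the varifolds thus follow from Theorem~\ref{mainth}(b) and (c). Finally, if $\Va_j=0$ for all $j\geq1$, then \eqref{mixed} says that $\nabla\Sigma_0=0$ on $\supp\mu$.
\end{proof}

\begin{corollary}
\label{smooth}
In the setting of Theorem~\ref{power}, with any normalization, suppose that $\supp\mu$ lies in an embedded $k$-dimensional $C^2$ submanifold $\Gamma$, with vector-valued second fundamental form ${\rm II}$. At every $x\in\supp\mu$ there are an orthonormal basis $\nu_1,\dots,\nu_k$ of $T_x\Gamma$ and numbers $t_1,\dots,t_k\in[0,1]$ such that
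\begin{equation}
\label{relaxed}
\sum_{i=1}^kt_i\,{\rm II}(\nu_i,\nu_i)=\nabla^\perp\log\Sigma_{t_1+\dots+t_k}(x).
\end{equation}
At $\mu$-a.e.\ point they can be chosen with $t_1+\dots+t_k=\dm(x)$.
\end{corollary}
\begin{proof}
Let $\phi$ be a locally defined $C^2$ function vanishing on $\Gamma$, and let $\zeta$ be a cut-off function. Taking $\xi=\zeta\phi\nabla\phi$ in~\eqref{balance} gives $S\nabla\phi\cdot\nabla\phi=0$ a.e., so the range of $S$ is tangent to $\Gamma$. Taking $\xi=\zeta\nabla\phi$ then gives $S:D^2\phi+G\cdot\nabla\phi=0$ a.e. For tangent vectors $\nu$ we have $D^2\phi\,\nu\cdot\nu=-\nabla\phi\cdot{\rm II}(\nu,\nu)$. Diagonalizing $S$ and using~\eqref{force}, we obtain~\eqref{relaxed} $\mu$-a.e. It extends to all of $\supp\mu$ by compactness of the set of bases and weights.
\end{proof}

\noindent
For $t_1=\dots=t_k=1$, condition~\eqref{relaxed} is~\eqref{amn}. For $t_1=\dots=t_k=0$, it is the normal part of the condition for spikes.

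\section{The Semi-linear Case}

Throughout this section $p=2$ and $f(s)=s^{q-1}$. Let $m\geq1$, $q>2$, and $q<2m/(m-2)$ if $m\geq3$. The equation $-\Delta U+U=U^{q-1}$ then has, up to translations, exactly one positive solution in $\R^m$ which vanishes at infinity. This is elementary for $m=1$, and follows from~\cite{gnn,kwong} for $m\geq2$. We denote its energy by $c_m$. The elements of $\mathcal B_m(z)$ vanish at infinity, since they are Lipschitz and square integrable. Hence, by scaling,
\begin{equation}
\label{quantum}
I_z(U)=c_m\Sigma_{n-m}(z)\quad\text{for every $U\in\mathcal B_m(z)$}.
\end{equation}

We can now say exactly when the limit is purely $k$-dimensional.

\begin{theorem}
\label{integral}
Let $1\leq k\leq n-1$, let $q$ be subcritical in dimension $n-k$, and let $(u_h)$ be admissible with $M_h=\eps_h^{n-k}$. For every nonnegative $\varphi\in C_c(\Omega)$,
\begin{equation}
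\label{massenergy}
\lim_{h\to\infty}\frac{\eps_h^{k-n}}2\int\varphi\,Vu_h^2\,dx\leq\theta_k\int\varphi\,d\mu.
\end{equation}
Equality holds for every such $\varphi$ if and only if $\Va_j=0$ for all $j<k$. In that case:
\begin{itemize}
\item[(a)] $\mu=c_{n-k}\Sigma_k\|\Va\|$ for an integral $k$-varifold $\Va$;
\vskip3pt
\item[(b)] $\Va$ has generalized mean curvature $\mathbf H=\nabla^\perp\log\Sigma_k$;
\vskip3pt
\item[(c)] a relatively open dense subset of the concentration set is a $k$-dimensional $C^1$ submanifold.
\end{itemize}
\end{theorem}
\begin{proof}
By~\eqref{partition}, the right-hand side of~\eqref{massenergy} minus the left-hand side is $\frac12\int\varphi\,(k-\dm)\,d\mu$. This is nonnegative by Theorem~\ref{mainth}(c). It vanishes for all $\varphi$ precisely when $\dm=k$ a.e., that is, when $\Va_j=0$ for $j<k$.

In that case $\Va=c_{n-k}^{-1}\Va_k$ has integer density, by Theorem~\ref{mainth}(d) and~\eqref{quantum}. Replacing $\xi$ by $\xi/\Sigma_k$ in~\eqref{mixed}, we get
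\[
\int\dvg_T\xi\,d\Va=-\int\xi\cdot\nabla^\perp\log\Sigma_k\,d\|\Va\|,
\]
which is (b). Assertion (c) holds for every integral varifold with locally bounded mean curvature, by Allard's regularity theorem \cite[\S24]{simon}.
\end{proof}

\begin{remark}
Equality holds in~\eqref{massenergy} as soon as $\eps_h^{k-n+2}|\Pi_{T(x)}\nabla u_h|^2\to0$ in $L^1_{\rm loc}$ near $\supp\mu$, for some continuous field of $k$-planes $T(x)$. Indeed, then $\dm\geq S:\Pi_T=k$. With $k=n-1$, this applies to radial solutions away from the origin, the case treated in~\cite{amn}. It also applies, in every dimension and codimension, to solutions which are close in energy to a ground state in the directions normal to a submanifold.
\end{remark}

We next show that lower dimensional parts can change the position of the concentration set. The solutions below are modelled on the periodic solutions of Dancer~\cite{dancer}, bent along a circle.

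\begin{theorem}
\label{example}
There are an annulus $\Omega=\{a<|x|<b\}\subset\R^2$, a positive radial potential $V\in C^\infty(\overline\Omega)$ with
\begin{equation}
\label{slopes}
-\frac23<\frac{rV'(r)}{V(r)}<0\quad\text{for $a\leq r\leq b$},
\end{equation}
and positive solutions $u_h\in H^1_0(\Omega)$ of
\[
-\eps_h^2\Delta u+V(x)u=u^3,
\]
admissible with $M_h=\eps_h$, such that $\mu$ is a positive multiple of the length measure on a circle $\{|x|=r_0\}\subset\Omega$. On this circle $0<\dm<1$, so $\Va_0$ and $\Va_1$ are both nonzero.
\end{theorem}

\noindent
Here $\Sigma_t=V^{1+t/2}$. By~\eqref{slopes}, $V$ has no critical points. No closed curve in $\Omega$ satisfies~\eqref{amn} either: at its outermost point the radial component of the curvature is at most $-1/r$, which is less than $\frac32V'/V$.

\begin{proof}
\emph{Step 1: a problem on cylinders.} For $L>0$ put
\[
c(L):=\inf\Big\{\frac{(\int|\nabla v|^2+v^2)^2}{\int v^4}:\ 0\neq v\in H^1(\R\times(\R/L\Z))\Big\}>0.
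\]
Let $c_\infty$ be the same infimum on $\R^2$. It is attained by the radially decreasing ground state $U$, and $c_\infty=\int U^4$. Rescaling the periodic variable shows that $c$ is continuous. We claim that
\begin{equation}
\label{cyl}
c(L)<c_\infty\ \text{ for all $L$},\qquad\lim_{L\to\infty}c(L)=c_\infty.
\end{equation}
The restriction of $U$ to the strip $\{|x_2|<L/2\}$ is a competitor for $c(L)$, because $U$ is even. Its outer normal derivative is negative, so $\int|\nabla U|^2+U^2\leq\int U^4$ over the strip. This gives the first assertion. For the second, choose functions $\chi_1,\chi_2$ supported in proper arcs of $\R/L\Z$, with $\chi_1^2+\chi_2^2=1$ and $|\chi_i'|\leq C/L$. Then
\[
\sqrt{c_\infty}\,\|v\|_4^2\leq\sqrt{c_\infty}\sum_i\|\chi_iv\|_4^2\leq\sum_i\|\chi_iv\|_{H^1}^2\leq(1+CL^{-2})\|v\|_{H^1}^2 .
\]

\smallskip\noindent
\emph{Step 2: the potential.} By~\eqref{cyl}, we can fix $L_0>c_\infty/c(1)>1$, and then $b>1$ with $c(bL_0)>c(L_0)$. Put $a=L_0^{-3/2}$. To a positive continuous function $V$ on $[a,b]$ associate
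\[
\Phi(r):=V(r)\,c\big(L_0r\sqrt{V(r)}\big).
\]
For $V(r)=\max\{r^{-2/3},1\}$ we have $\Phi(a)=L_0c(1)$, $\Phi(1)=c(L_0)$ and $\Phi(b)=c(bL_0)$. Hence
\begin{equation}
\label{well}
\Phi(1)<\min\{\Phi(a),\Phi(b)\}.
\end{equation}
As a function of $\log r$, the logarithm of this potential has slope in $[-\frac23,0]$. It can therefore be approximated uniformly by smooth functions with slope in $(-\frac23,0)$. We fix a smooth $V$ satisfying both~\eqref{slopes} and~\eqref{well}.

\smallskip\noindent
\emph{Step 3: the solutions.} Let $\eps=\eps_h=2\pi/(hL_0)$, and set
\[
Q(u):=\int_\Omega\eps^2|\nabla u|^2+Vu^2,\qquad\mathcal R_h(u):=\frac{Q(u)^2}{h\eps^2\int_\Omega u^4}.
\]
Let $\gamma_h$ be the minimum of $\mathcal R_h$ among the nonzero functions in $H^1_0(\Omega)$ which are invariant under the rotation by $2\pi/h$. By symmetric criticality and the maximum principle, a suitable multiple $u_h$ of a nonnegative minimizer is a positive solution. It satisfies $Q(u_h)=\int u_h^4=h\eps^2\gamma_h$.

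Consider an invariant function supported in $A_\sigma(r)=\{x:||x|-r|<\sigma\}$, where $r\in[a,b]$ and $\sigma$ is small. Let $\beta$ be the polar angle. In the variables $\eps^{-1}\sqrt{V(r)}\,(|x|-r,\,r\beta)$, it becomes a function on the cylinder of period $L_0r\sqrt{V(r)}$. Up to a factor $1+O(\sigma)$, its quotient $\mathcal R_h$ equals $V(r)$ times the quotient of Step 1. Thus
\begin{equation}
\label{local}
\mathcal R_h\geq(1-C\sigma)\Phi(r)\quad\text{for such functions}.
\end{equation}
Conversely, transplanting compactly supported functions from the cylinder to a minimum point of $\Phi$, which is interior by~\eqref{well}, we get $\limsup\gamma_h\leq\min\Phi$.

Along a subsequence, $\gamma_h\to\gamma\leq\min\Phi$, and $u_h^4\,dx/\int u_h^4$ converges to a rotation invariant probability measure $\varpi$ on $\overline\Omega$. Let $r_0$ be the modulus of a point of $\supp\varpi$. For radial $\chi\in C^1_c(A_\sigma(r_0))$, the equation gives
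\[
Q(\chi u_h)=\int\chi^2u_h^4+\eps^2\int|\nabla\chi|^2u_h^2=\Big(\int\chi^2d\varpi+o(1)\Big)\int u_h^4.
\]
Then \eqref{local} yields $\gamma(\int\chi^2d\varpi)^2\geq(1-C\sigma)\Phi(r_0)\int\chi^4d\varpi$. We let $\chi$ increase to the indicator function of $A_\sigma(r_0)$, divide by $\varpi(A_\sigma(r_0))>0$, and let $\sigma\to0$. The result is
\[
\gamma\,\varpi(\{|x|=r_0\})\geq\Phi(r_0)\geq\min\Phi\geq\gamma.
\]
Therefore $\gamma=\Phi(r_0)=\min\Phi>0$, and $\varpi$ is the uniform measure on $\{|x|=r_0\}$. By~\eqref{well}, $a<r_0<b$.

\smallskip\noindent
\emph{Step 4: conclusion.} We have $Q(u_h)\leq C\eps$, and each sector of angle $2\pi/h$ contributes at most $C\eps^2$. So the functions $u_h(x+\eps\,\cdot)$ are bounded in $H^1$ on unit balls, and hence in $L^\infty$ by elliptic regularity in the plane. The sequence is thus admissible with $M_h=\eps_h$, and \eqref{partition} gives $\mu=\frac{\pi\gamma}{2L_0}\varpi$. By Corollary~\ref{smooth},
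\[
\frac{\dm}{1+\dm/2}=-\frac{r_0V'(r_0)}{V(r_0)}\in\Big(0,\frac23\Big),
\]
which means that $0<\dm<1$.
\end{proof}

One question remains open. Theorem~\ref{power} gives necessary conditions, while \cite{dkw,wwy,msy} and Theorem~\ref{example} realize only some of the configurations which they allow. Which solutions $(\Va_0,\dots,\Va_n)$ of~\eqref{mixed} are limits of positive solutions of~\eqref{problem}?

\end{document}
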